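\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}\newcommand{\sB}{\mathsf B}\newcommand{\sM}{\mathsf M}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\II}{\mathbb I}\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\EE}{\mathbb E}
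\newcommand{\eps}{\varepsilon}\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Spectral gap and logarithmic Sobolev inequality\\ for quantum Gibbs samplers with conserved charges\\ and diffusive decoherence times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A thermal bath that respects a continuous symmetry can only transport the associated charges, so equilibration should be diffusive. For classical lattice gases this is the theorem of Lu and Yau. We prove a quantum counterpart for finite-range Hamiltonians with non-commuting terms, on a cube of side $L$ with $n$ sites, in any dimension and above a fixed temperature. The symmetries covered include particle number conservation and $\mathrm{SU}(q)$ invariance. There are three main results. First, the spectral gap of the symmetric Gibbs sampler is of exact order $L^{-2}$, uniformly in the charge sector. Second, the sampler satisfies a weak logarithmic Sobolev inequality relative to its decoherence-free algebra, with constant $O(L^2\ln n)$ and defect $O(\ln n)$. For hard-core particles at a density bounded away from $0$ and $1$, the constant is $O(L^2)$ and there is no defect. Third, every initial state equilibrates in time $O(L^2\ln^2 n)$, and in time $O(L^2\ln n)$ in the latter case. The proof iterates, along a quantum jump process, an entropy inequality of the kind introduced by Bardet and Rouz\'e for non-primitive semigroups.
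\end{abstract}

\section{Introduction}

Many environments exchange energy with a system but not particles or spin. The system then relaxes to a canonical state, and the relaxation is limited by the transport of the conserved quantities. The classical model for this is Kawasaki dynamics. Lu and Yau \cite{LY} proved that, under a mixing condition which holds at high temperature, its spectral gap on a cube of side $L$ is of order $L^{-2}$. The corresponding logarithmic Sobolev inequality (LSI) is due to Yau \cite{Yau}; see also \cite{CM,CMR,BCDP}.

For non-commuting Hamiltonians, quasi-local quantum Markov semigroups (QMS) in exact detailed balance with the Gibbs state were constructed in \cite{CKG,DLL}. When they are primitive, their convergence is now well understood. The gap is independent of the volume at high temperature \cite{RFA} and in one dimension \cite{BC}. Chen, Ding and Lu \cite{CDL} proved volume-independent LSIs in both regimes, and further results on entropy decay and rapid mixing appear in \cite{GGW,RF}. All of this is the quantum theory of Glauber dynamics: the bath acts freely on each site, and local perturbations disappear at a constant rate. With a conservation law this mechanism is absent. The gap closes as $L\to\infty$, so the interaction is no longer a small perturbation compared with it.

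Symmetric quantum dynamics have been analysed when the reference state is the trace, for instance by transference of group random walks \cite{BJLRF} or for $\mathrm U(1)$-symmetric random circuits \cite{Yada}. Transference also applies when the Hamiltonian is permutation invariant \cite{BBLRS}. To our knowledge, for a general non-commuting lattice Hamiltonian at finite temperature, not even a polynomial bound on the relaxation time of a charge-conserving sampler was available. This article establishes the diffusive bound.

\paragraph{Informal presentation:}
A symmetric sampler is not primitive. It fixes the algebra $\cN$ generated by the symmetry, and a state $\rho$ converges to its projection $E_*(\rho)$. Bardet and Rouz\'e \cite{BR} developed hypercontractivity for this situation by amalgamating the $\mathbb L_p$ norms over $\cN$. The associated entropy is $D(\rho\|E_*(\rho))$. They showed that an LSI for this entropy must have a defect, and that a \emph{weak} inequality
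\begin{equation}\label{weak}
D(\rho\|E_*(\rho))\le c_1\,\cE(\sqrt\rho)+c_2
\end{equation}
is nevertheless enough to control decoherence. The inequality is used at short times and the gap $\lambda$ afterwards, and the price for $\cN$ is governed by its block structure. This suits our problem, because $\cN$ has only polynomial dimension. However, the universal constant of \cite{BR} is $c_1=O(n/\lambda)$, so both $\lambda$ and $c_1$ must be estimated by other means.

Our starting point is the Rothaus-type inequality of \cite[Section 4.2]{BR}. It bounds the entropy of an observable by the entropy of its fluctuation around $\cN$, up to quadratic terms. We prove an infinitesimal version that can be iterated. In it the fluctuation is resolved into commutators with exchanges of pairs of sites. Each iteration removes two sites from the system, and a Bochner inequality shows that the expected number of iterations is bounded by the initial Dirichlet energy. What remains at the end is symmetric outside the removed sites, and its entropy is controlled by the index of $\cN$ in a slightly larger algebra.

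This argument uses exchanges between arbitrary pairs of sites. To return to nearest neighbours we need a moving particle lemma. The naive proof shifts all the spins along a path, at a cost exponential in its length. We avoid this cost by writing the Gibbs state as a mixture of states in which most sites are maximally mixed.

\subsection*{Our contribution}
We determine the order of the spectral gap (Theorem \ref{thm:gap}), prove \eqref{weak} with diffusive constants (Theorem \ref{thm:lsi}), and bound the decoherence time from both sides, up to logarithms (Theorem \ref{thm:deco}). No translation invariance is needed. For the canonical ensemble at non-extreme densities we obtain an LSI without defect and with constant $O(L^2)$ (Corollary \ref{cor:u1}).

Several ingredients have known precursors. The Bochner method for Kawasaki dynamics is from \cite{BCDP}, and the reduction to three sites is from \cite{Cap}. Commutator forms twisted by imaginary time serve as auxiliary Dirichlet forms in \cite{BC}. Lemma \ref{lem:sep} is a quantitative variant of the separability theorem of Bakshi, Liu, Moitra and Tang \cite{BLMT}. A classical moving particle lemma in inhomogeneous fields is proved in \cite{Qua}. Lemma \ref{lem:jump} is also related to the martingale convexity inequality of Ricard and Xu \cite{RX}.

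\subsection*{Layout of the paper}
Section \ref{s2} introduces the model and states the results. Section \ref{s3} compares the Dirichlet form of the sampler with a mean-field form. Section \ref{s4} proves the Poincar\'e inequality and the LSI, and Section \ref{s5} shows that the order of the gap is optimal. Decoherence times are treated in Section \ref{s6} and the canonical ensemble in Section \ref{s7}. Routine locality estimates are proved in Appendix \ref{app}.

\section{Preliminaries and statement of the main results}\label{s2}

\subsection{Symmetric Gibbs states and their decoherence-free algebra}
Let $\Lambda=\{1,\dots,L\}^d$, $n=L^d\ge8$ and $\cH=(\CC^q)^{\otimes\Lambda}$. A \emph{pair} is any two-element subset $e\subset\Lambda$, and a \emph{bond} $b$ is a pair of nearest neighbours. The swap of the two sites of $e$ is denoted by $S_e$.

Fix a unital $*$-subalgebra $\fb\ne\CC\II$ of $M_q(\CC)$. The symmetry group $G$ is the unitary group of $\fb$, acting by $u\mapsto u^{\otimes n}$. Particle number conservation corresponds to $q=2$ with $\fb$ diagonal, and $\mathrm{SU}(q)$ invariance to $\fb=M_q(\CC)$.

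Let $\fa$ be the commutant of $\fb$, and let $\cU$ be a finite group of unitaries spanning $\fa$. For $Z\subset\Lambda$, let $\Gamma_Z$ be the finite group generated by the permutations of the sites in $Z$ and by the copies of $\cU$ on those sites. Its commutant on $Z$ consists of the permutation-invariant elements of $\fb^{\otimes Z}$, and these are spanned by the $u^{\otimes Z}$, $u\in G$. Hence $\cA_Z:=\operatorname{span}\Gamma_Z$ is the algebra of all $G$-invariant operators supported on $Z$. We put $\cN:=\Gamma_\Lambda'$, so that $\dim\cN\le(n+1)^{q^2}$.

We consider Hamiltonians and Gibbs states
\[
H=\sum_Z\Phi_Z,\qquad \Phi_Z=\Phi_Z^*\in\cA_Z,\qquad\|\Phi_Z\|\le J,\qquad \sigma=\e^{-\beta H}/\Tr\e^{-\beta H},
\]
where $Z$ runs over the boxes in $\Lambda$ with sides at most $r$. Any $G$-invariant finite-range Hamiltonian has this form, after averaging its terms over $G$. The terms need not commute with each other.

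Since $\sigma$ commutes with $\cN$, there is a decomposition $\cH=\bigoplus_{i\in I}\cH_i\otimes\cK_i$ in which $\cN=\bigoplus_i\cB(\cH_i)\otimes\II$ and $\sigma$ is a multiple of $\II\otimes\tau_i$ on each block, for some states $\tau_i$. Let $P_i$ be the projections onto the blocks, which we call \emph{sectors}. The $\sigma$-preserving conditional expectation $E$ onto $\cN$ has predual
\[
E_*(\rho)=\bigoplus_i\Tr_{\cK_i}(P_i\rho P_i)\otimes\tau_i .
\]
For a non-zero central projection $P=\sum_{i\in I_P}P_i$ of $\cN$, define
\[
\Delta(P):=\sum_{i\in I_P}\dim\cH_i\le(n+1)^{q^2},\qquad \omega:=\frac1{\Delta(P)}\bigoplus_{i\in I}\II\otimes\tau_i,\qquad\omega_P:=P\omega .
\]
Then $\omega_P$ is a state, and $\omega$ is $\sigma$ multiplied by a positive definite central element of $\cN$. Every $E_*$-invariant state supported in $P$ is at most $\Delta(P)\,\omega_P$. By the chain rule for relative entropy, $D(\rho\|E_*(\rho))\le D(\rho\|\omega_P)$ whenever $\rho=P\rho P$.

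Write $\bar Y$ for the average of $gYg^*$ over $g\in\Gamma_\Lambda$. The \emph{index per site} $\kappa(P)$ is the smallest $\kappa\ge2$ such that
\begin{equation}\label{index}
Y\le\kappa^{|S|}\,\bar Y\quad\text{whenever }|S|\le n/2\text{ and }Y=PYP\ge0\text{ commutes with }\Gamma_{\Lambda\setminus S}.
\end{equation}
This is an index in the sense of Pimsner and Popa \cite{PP}. We show in Lemma \ref{lem:end} that $\kappa(P)\le n|\cU|$.

\subsection{The sampler and its Dirichlet form}
We give $\cB(\cH)$ the Hilbert--Schmidt inner product. Its elements, regarded as vectors, are denoted by $\psi,\varphi$, and $\|\psi\|$ is the Hilbert--Schmidt norm. For other operators $\|\cdot\|$ is the operator norm. For $z\in\CC$ we write $A(z):=\sigma^{iz}A\sigma^{-iz}$.

The set $\cW$ of couplings to the bath consists of the swaps $S_b$ on all bonds and, on every site, a fixed basis of $\fa$ made of self-adjoint contractions. Fix a real filter $\chi$ with $\int\chi=1$ and $\int|\chi(s)|\e^{|s|/2}ds<\infty$, for instance a Gaussian. For $W\in\cW$, put $V_W:=\int\chi(s)W(s)\,ds$, and let $K_W$ be the self-adjoint solution of $K_W\sqrt\sigma+\sqrt\sigma K_W=V_W\sqrt\sigma\,V_W$. Define
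\begin{equation}\label{gen}
\sL\psi:=\sum_{W\in\cW}\big(K_W\psi+\psi K_W-V_W\psi V_W\big),\qquad
\cL(X):=-\sigma^{-1/4}\,\sL\big(\sigma^{1/4}X\sigma^{1/4}\big)\,\sigma^{-1/4}.
\end{equation}
Then $\cL$ is the KMS-symmetric Lindbladian of Ding, Li and Lin \cite{DLL}, with jump operators $\sigma^{1/4}V_W\sigma^{-1/4}$. It generates a QMS $\cP_t=\e^{t\cL}$ that preserves $\sigma$. The operator $\sL$ commutes with left and right multiplication by $\cN$. The Dirichlet form is $\cE(\psi):=\langle\psi,\sL\psi\rangle$. In the notation of \cite{BR}, $\cE(\sqrt\rho)$ and $\frac12D(\rho\|E_*(\rho))$ are the form $\cE_{2,\cL}$ and the entropy $\operatorname{Ent}_{2,\cN}$ of the same observable.

Throughout, $\beta_0,c,C$ are positive constants that depend only on $d,q,r,J$ and the fixed choices of $\cU$, $\chi$ and the basis of $\fa$. They do not depend on $L$, $H$, $P$ or $\beta$. The constants $c,C$ may change from line to line, and $\beta_0$ is decreased finitely many times. We always assume $0\le\beta\le\beta_0$.

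\subsection{Spectral gap and weak logarithmic Sobolev inequality}

\begin{theorem}\label{thm:gap}
The kernel of $\cL$ is $\cN$, and the spectral gap $\lambda$ of $\cL$ satisfies
\[
cL^{-2}\le\lambda\le CL^{-2}.
\]
\end{theorem}

The lower bound holds on all of $\cB(\cH)$. It therefore covers every sector, as well as the coherences between sectors.

\begin{theorem}\label{thm:lsi}
For every non-zero central projection $P\in\cN$ and every state $\rho=P\rho P$,
\[
D(\rho\|E_*(\rho))\le D(\rho\|\omega_P)\le CL^2\ln\kappa(P)\;\cE(\sqrt\rho)+\ln\Delta(P).
\]
In particular, \eqref{weak} holds for all states with $c_1=CL^2\ln n$ and $c_2=C\ln n$.
\end{theorem}

Some defect is unavoidable for $P=\II$, by \cite[Section 5]{BR}.

\subsection{Application to decoherence times}
For $0<\eps<1$, let $\tau_P(\eps)$ be the first time $t$ at which $\|\cP_{*t}(\rho)-E_*(\rho)\|_1\le\eps$ for all states $\rho=P\rho P$.

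\begin{theorem}\label{thm:deco}
We have $\tau_P(\eps)\le CL^2\big(\ln\kappa(P)\ln n+\ln\eps^{-1}\big)$. In particular,
\[
cL^2\ln\eps^{-1}\le\tau_\II(\eps)\le CL^2\big(\ln^2n+\ln\eps^{-1}\big).
\]
\end{theorem}

\begin{corollary}\label{cor:u1}
Let $q=2$ and let $\fb$ be the diagonal algebra. For $0<N<n$, let $P_N$ be the projection onto $N$ particles, $\sigma_N=P_N\sigma/\Tr(P_N\sigma)$ the canonical Gibbs state, and $\alpha=\min(N,n-N)/n$. Then every $N$-particle state satisfies
\[
D(\rho\|\sigma_N)\le CL^2\ln(1/\alpha)\,\cE(\sqrt\rho),
\]
and is $\eps$-close to $\sigma_N$ in trace norm after time $CL^2\big(\ln(1/\alpha)\ln n+\ln\eps^{-1}\big)$.
\end{corollary}

\begin{remark}
Averaging \eqref{gen} over the modular group gives a Davies generator with the couplings $\cW$. The entropy and the distance to $\cN$ are invariant under that group. So the lower bound on the gap and Theorem \ref{thm:lsi} also hold for this Davies generator, and with them the upper bounds on decoherence times.
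\end{remark}

\section{Comparison of Dirichlet forms}\label{s3}

\subsection{Derivations and locality}
For $A\in\cB(\cH)$, put $\tilde A:=A(i/2)=\sigma^{-1/2}A\sigma^{1/2}$ and $\delta_A\psi:=A\psi-\psi\tilde A$. For real $t$ one checks that
\begin{equation}\label{rules}
\delta_A(X\sqrt\sigma)=[A,X]\sqrt\sigma,\qquad
\delta_{AB}\psi=A\,\delta_B\psi+(\delta_A\psi)\tilde B,\qquad
\|\delta_{A(t)}\psi\|=\|\delta_A(\sigma^{-it}\psi\sigma^{it})\|.
\end{equation}
For a pair $e$ and a set $S\subset\Lambda$, define positive operators on the Hilbert--Schmidt space by
\[
h_e:=\frac1{2|\Gamma_e|}\sum_{U\in\Gamma_e}\delta_U^*\delta_U,\qquad
\sB:=\sum_{\text{bonds }b}h_b,\qquad
\sM_S:=\frac1n\sum_{e\subset\Lambda\setminus S}h_e\quad(|S|\le n/2).
\]
We set $\sM_S:=0$ when $|S|>n/2$. By \eqref{rules}, for $|S|\le n/2$,
\[
\ker\sM_S=\Gamma'_{\Lambda\setminus S}\sqrt\sigma,\qquad \ker\sB=\ker\sM_\emptyset=\cN\sqrt\sigma .
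\]

\begin{lemma}\label{lem:loc}
\begin{enumerate}
\item[(i)] If $A$ is supported on a pair or on a box with sides at most $r$, then $\|A(z)-A\|\le C\beta\|A\|$ for $|z|\le1$.
\item[(ii)] If $U\in\Gamma_e$, $U'\in\Gamma_{e'}$ and $e\cap e'=\emptyset$, then $\|[\tilde U,(\tilde U')^*]\|\le C\beta\,\e^{-\dist(e,e')}$.
\item[(iii)] Let $\mathcal F$ be a set of pairs forming a connected graph on a set $Z$ with $|Z|\le r^d+2$. Then
\[
\|\delta_A\psi\|\le C\|A\|\sum_{e\in\mathcal F}\|h_e^{1/2}\psi\|\qquad\text{for all }A\in\cA_Z.
\]
\item[(iv)] If $B\in\cA_e$ for a pair $e$, $\|B\|\le1$ and $y\in[-1,1]$, then
\[
\|\delta_{[H,B](iy)}\psi\|\le C\|\delta_B\psi\|+C\sum_b\e^{-\dist(b,e)}\|h_b^{1/2}\psi\|.
\]
\end{enumerate}
\end{lemma}
The proof is in Appendix \ref{app}. We apply the lemma to two quadratic forms:
\[
\cQ_\cW(\psi):=\sum_{W\in\cW}\|\delta_W\psi\|^2,\qquad
\cQ_S(\psi):=\langle\psi,\sM_S\psi\rangle+|S|\,\|\psi\|^2\quad(|S|\le n/2).
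\]
Both can be written as $\cQ(\psi)=\sum_jm_j\|\delta_{B_j}\psi\|^2+s\|\psi\|^2$, with contractions $B_j\in\cA_{e_j}$ and weights $m_j,s\ge0$. Both satisfy
\begin{equation}\label{adm}
\sum_{j:\,x\in e_j}m_j\le C\quad\text{for all }x\in\Lambda,\qquad\qquad\langle\psi,\sB\psi\rangle\le C\cQ(\psi).
\end{equation}
The first condition is clear. For $\cQ_\cW$ the second follows from the Leibniz rule in \eqref{rules} and part (i), and part (iii) gives the converse bound $\cQ_\cW(\psi)\le C\langle\psi,\sB\psi\rangle$. For $\cQ_S$, the bonds meeting $S$ contribute at most $C|S|\|\psi\|^2$. For any other bond $\{u,v\}$, part (iii) gives $h_{\{u,v\}}\le C(h_{\{u,w\}}+h_{\{v,w\}})$, and we average over the at least $n/4$ sites $w\notin S\cup\{u,v\}$.

\begin{lemma}\label{lem:flow}
For either of these forms, all $t\in\RR$ and all $y\in[-1,1]$,
\[
\Big(\sum_jm_j\|\delta_{B_j(t+iy)-B_j}\psi\|^2\Big)^{1/2}\le C\beta\,\e^{|t|/2}\,\cQ(\psi)^{1/2}.
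\]
\end{lemma}
\begin{proof}
Lemma \ref{lem:loc}(iv), the Cauchy--Schwarz inequality and \eqref{adm} give
\[
\sum_jm_j\|\delta_{[H,B_j](iy)}\psi\|^2\le C\cQ(\psi).
\]
Put $\psi_t=\sigma^{-it}\psi\sigma^{it}$. By \eqref{rules}, $\cQ(\psi_t)=\sum_jm_j\|\delta_{B_j(t)}\psi\|^2+s\|\psi\|^2$, and
\[
\sum_jm_j\|\delta_{[H,B_j](t+iy)}\psi\|^2\le C\cQ(\psi_t).
\]
Since $B_j'(z)=-i\beta[H,B_j](z)$, the case $y=0$ yields $|\frac d{dt}\cQ(\psi_t)|\le C\beta\,\cQ(\psi_t)$. Hence $\cQ(\psi_t)\le\e^{C\beta|t|}\cQ(\psi)$. Integrating $B_j'$ from $0$ to $t$ and then to $t+iy$ bounds the left side of the claim by $C\beta(1+|t|)\e^{C\beta|t|}\cQ(\psi)^{1/2}$.
\end{proof}

\begin{proposition}\label{prop:bare}
$c\,\sB\le\sL\le C\,\sB$.
\end{proposition}
\begin{proof}
We first check the known integral formula \cite{Park,RFA}
\begin{equation}\label{park}
\sL=\sum_W\int_\RR\delta_{A_W(t)}^*\delta_{A_W(t)}\,\frac{dt}{\cosh2\pi t},\qquad A_W:=V_W(-i/4).
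\end{equation}
For $A=A_W(t)$ we have $\tilde A=A^*$, so
\[
\delta_A^*\delta_A\psi=A^*A\psi+\psi A^*A-A\psi A-A^*\psi A^*.
\]
Decompose $V_W=\sum_\nu V_\nu$ with $[\ln\sigma,V_\nu]=\nu V_\nu$. The last two terms equal
\[
-\sum_{\nu,\nu'}2\cosh\big(\tfrac{\nu+\nu'}4\big)\,\e^{i(\nu+\nu')t}\,V_\nu\psi V_{\nu'}.
\]
Since $\int\e^{ist}(\cosh2\pi t)^{-1}dt=(2\cosh(s/4))^{-1}$, they integrate to $-V_W\psi V_W$. The first two terms integrate to $K\psi+\psi K$ for some $K=K^*$, and $\delta_A\sqrt\sigma=0$ forces $K=K_W$. This proves \eqref{park}.

Now $A_W(t)-W=\int\chi(s)\,(W(s+t-i/4)-W)\,ds$, and the weight in \eqref{park} has mass $1/2$. By Lemma \ref{lem:flow} and Minkowski's inequality,
\[
\big|\cE(\psi)^{1/2}-(\cQ_\cW(\psi)/2)^{1/2}\big|\le C\beta\,\cQ_\cW(\psi)^{1/2}.
\]
For small $\beta_0$, the form $\cE$ is therefore comparable to $\cQ_\cW$, and hence to $\sB$.
\end{proof}

\subsection{A moving particle lemma}

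\begin{lemma}\label{lem:sep}
The state $\sigma$ is a convex combination of product states $q^{-n}\bigotimes_x\varrho_x$ with $\Tr\varrho_x=q$ and $\frac45\II\le\varrho_x\le\frac65\II$.
\end{lemma}
\begin{proof}
Let $t_1,\dots,t_{q^2-1}$ be a basis of the traceless matrices made of self-adjoint contractions. For $\theta=(a,s)$ with $s=\pm1$, put $\varrho(\theta)=\II+st_a/5$ and define a linear functional
\[
\ell_\theta\Big(c_0\II+\sum_{a'}c_{a'}t_{a'}\Big):=c_0+5(q^2-1)\,s\,c_a .
\]
Averaging over $\theta$ gives $\EE_\theta[\ell_\theta(A)\varrho(\theta)]=A$ for every $A\in M_q(\CC)$. Taking tensor products,
\[
\e^{-\beta H}=\EE_{(\theta_x)}\Big[p(\theta)\bigotimes_x\varrho(\theta_x)\Big],\qquad p(\theta):=\Big(\bigotimes_x\ell_{\theta_x}\Big)(\e^{-\beta H}).
\]
It suffices to show that $p(\theta)>0$.

Call a non-empty family $\cC$ of interaction boxes a \emph{polymer} if it is connected under overlap. Two polymers are compatible if their supports are disjoint. Put
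\[
w_\cC:=\sum_{\mathcal D\subset\cC}(-1)^{|\cC\setminus\mathcal D|}\exp\Big(-\beta\sum_{Z\in\mathcal D}\Phi_Z\Big).
\]
This self-adjoint operator collects the terms of the exponential series in which every $Z\in\cC$ occurs, so $\|w_\cC\|\le(\e^{\beta J}-1)^{|\cC|}$. By inclusion--exclusion, $\e^{-\beta H}$ is the sum of $\prod w_\cC$ over all families of pairwise compatible polymers.

Since $\ell_\theta(\II)=1$, the number $p(\theta)$ is a scalar polymer partition function. Its activities $\zeta(\cC)=(\bigotimes\ell_{\theta_x})(w_\cC)$ are real and satisfy $|\zeta(\cC)|\le(C\beta)^{|\cC|}$. By the theorem of Koteck\'y and Preiss \cite{KP}, such a partition function does not vanish if
\[
\sum_{\cC'\text{ incompatible with }\cC}|\zeta(\cC')|\,\e^{|\cC'|}\le|\cC|\qquad\text{for all }\cC.
\]
Each box meets boundedly many others, so this condition holds for small $\beta_0$. It persists when all activities are scaled down to $0$, where the partition function equals $1$. Thus $p(\theta)>0$.
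\end{proof}

For $\varrho\ge0$ put $|X|_\varrho^2:=\Tr(\varrho X^*X)$, and write $\nabla_eX:=X-S_eXS_e$. Then $\|\delta_{S_e}(X\sqrt\sigma)\|=|\nabla_eX|_\sigma$. The next proof relies on the fact that $|X|^2_\varrho$ is linear in $\varrho$.

\begin{proposition}\label{prop:move}
$\sM_\emptyset\le CL^2\,\sB$.
\end{proposition}
\begin{proof}
Let $x=z_0,\dots,z_\ell=y$ be a self-avoiding lattice path with bonds $b_i=\{z_{i-1},z_i\}$. We claim that
\begin{equation}\label{move}
|\nabla_{\{x,y\}}X|_\sigma^2\le C\ell\sum_{i=1}^\ell|\nabla_{b_i}X|_\sigma^2 .
\end{equation}
By Lemma \ref{lem:sep} and linearity, we may replace $\sigma$ by $\varrho=\bigotimes\varrho_z$ with $\frac45\II\le\varrho_z\le\frac65\II$. At the cost of a bounded factor we may also take $\varrho_x=\varrho_y=\II$.

We use the following telescoping identity. If $\pi=S_{e_1}\cdots S_{e_m}$, then $X-\pi X\pi^*=\sum_i\pi_i(\nabla_{e_i}X)\pi_i^*$, where $\pi_i=S_{e_1}\cdots S_{e_{i-1}}$. The swap of the two ends of a chain is a product of swaps of its links in which each link occurs at most twice. A permutation $\pi$ of $z_j,\dots,z_k$ satisfies $\pi^*\varrho\pi\le(3/2)^{g+1}\varrho$, where $g=k-j$. Hence
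\begin{equation}\label{crude}
|\nabla_{\{z_j,z_k\}}X|_\varrho^2\le4g\,(3/2)^{g+1}\sum_{j<i\le k}|\nabla_{b_i}X|_\varrho^2 .
\end{equation}

At each interior site of the path write $\varrho_z=\frac45\II+r_z$, so that $0\le r_z\le\frac13\varrho_z$. Expanding gives $\varrho=\sum_A\varrho_A$, where $A$ consists of $x$, $y$ and the interior sites at which $\frac45\II$ is chosen. Permutations of $A$ commute with $\varrho_A$, so conjugation by them preserves $|\cdot|_{\varrho_A}$. Telescoping along $A$ therefore gives
\[
|\nabla_{\{x,y\}}X|_{\varrho_A}^2\le4\ell\sum_{z_j,z_k\text{ consecutive in }A}|\nabla_{\{z_j,z_k\}}X|_{\varrho_A}^2 .
\]
The sum of $\varrho_A$ over all $A$ in which $z_j$ and $z_k$ are consecutive is at most $3^{-(g-1)}\varrho$. We now sum over $A$ and use \eqref{crude}. Each bond lies in at most $g$ intervals of length $g$, and $\sum_gg^22^{-g}<\infty$. This proves \eqref{move}.

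By the Leibniz rule, $\langle\psi,h_{\{x,y\}}\psi\rangle$ is at most a constant times the sum of $\|\delta_{S_{\{x,y\}}}\psi\|^2$ and the energies $\langle\psi,h_b\psi\rangle$ of one bond at $x$ and one bond at $y$. Join each pair by the path that adjusts the coordinates in order. These paths have length at most $dL$, and each bond lies on at most $CLn$ of them. Summing \eqref{move} over all pairs and dividing by $n$ gives the result.
\end{proof}

\section{The Poincar\'e and logarithmic Sobolev inequalities}\label{s4}

For $|S|\le n/2$, write $\sM_S=\sum_jT_j^*T_j$. Here $j=(e_j,U_j)$ runs over $e_j\subset\Lambda\setminus S$ and $U_j\in\Gamma_{e_j}$, and
\[
T_j:=m_j^{1/2}\delta_{U_j},\qquad m_j:=(2n|\Gamma_{e_j}|)^{-1}.
\]
For $|S|>n/2$ the index set is empty.

\subsection{A Bochner inequality}

\begin{proposition}\label{prop:boch}
For every $S$,
\[
\sum_jT_j^*\,\sM_{S\cup e_j}\,T_j\le\sM_S^2-\tfrac18\sM_S .
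\]
In particular, the non-zero spectrum of $\sM_S$ lies in $[\frac18,\infty)$.
\end{proposition}
\begin{proof}
We may assume $m:=n-|S|\ge n/2$. Split $\sM_S^2=n^{-2}\sum_{e,e'}h_eh_{e'}$ according to whether $e$ and $e'$ intersect.

\emph{Disjoint pairs.} If $e_j\cap e_k=\emptyset$, then $T_j$ and $T_k$ commute. Hence
\[
\langle T_j^*T_j\psi,T_k^*T_k\psi\rangle=\|T_kT_j\psi\|^2+\langle T_j\psi,[T_j,T_k^*]\,T_k\psi\rangle .
\]
The operator $[\delta_{U_j},\delta_{U_k}^*]$ is right multiplication by $[\tilde U_k^*,\tilde U_j]$, which is bounded in Lemma \ref{lem:loc}(ii). Moreover $\sum_{e'}\e^{-\dist(e,e')}\le Cn$. The last terms therefore sum, in absolute value, to at most
\[
\frac{C\beta}{n^2}\sum_{e,e'}\e^{-\dist(e,e')}\|h_e^{1/2}\psi\|\,\|h_{e'}^{1/2}\psi\|\le C\beta\,\langle\psi,\sM_S\psi\rangle .
\]
The terms $\|T_kT_j\psi\|^2$ sum to at least $\sum_j\langle T_j\psi,\sM_{S\cup e_j}T_j\psi\rangle$.

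\emph{Intersecting pairs.} For a set $Z$ of three sites put $h_Z=\sum_{e\subset Z}h_e$. Counting terms inside $\Lambda\setminus S$,
\begin{equation}\label{tri}
\sum_{e\cap e'\ne\emptyset}h_eh_{e'}=\sum_{|Z|=3}h_Z^2-(m-3)\sum_eh_e^2 .
\end{equation}
At $\beta=0$, $h_{\{x,y\}}$ is the projection $1-\frac12\pi_x\pi_y(1+\Ad S_{\{x,y\}})$, where $\pi_x$ is the average of $\Ad u$ over the copy of $\cU$ at $x$. These projections commute with every $\pi_z$. On a joint eigenspace of the $\pi_x$, $x\in Z$, on which some $\pi_x$ vanishes, we have $h_Z\ge2$. On the remaining eigenspace, $h_Z=\frac12(3-\sum_{e\subset Z}\Ad S_e)$. The sum of the transpositions of $\mathfrak S_3$ has eigenvalues $3,0,-3$. So at $\beta=0$ the non-zero spectrum of $h_Z$ is at least $3/2$.

By Lemma \ref{lem:loc}(i), each $h_e$ differs in norm by at most $C\beta$ from its value at $\beta=0$. The kernel $\Gamma_Z'\sqrt\sigma$ of $h_Z$ has a dimension that does not depend on $\beta$. Weyl's inequality gives
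\[
h_Z^2\ge(\tfrac32-C\beta)h_Z,\qquad h_e^2\le(1+C\beta)h_e .
\]
Each pair lies in $m-2$ triples, and $\frac32(m-2)-(m-3)=m/2$. Thus \eqref{tri} is at least $m(\frac12-C\beta)\sum_eh_e$.

The intersecting pairs therefore contribute at least $(\frac14-C\beta)\sM_S$ to $\sM_S^2$. The claim follows for small $\beta_0$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:gap}]
By Proposition \ref{prop:bare}, $\ker\sL=\cN\sqrt\sigma=\sigma^{1/4}\cN\sigma^{1/4}$, so $\ker\cL=\cN$. Let $\Pi$ be the orthogonal projection onto $\ker\sL$. Propositions \ref{prop:bare}, \ref{prop:move} and \ref{prop:boch} give
\begin{equation}\label{chain}
\sL\ge cL^{-2}\,\sM_\emptyset\ge\tfrac18cL^{-2}(1-\Pi).
\end{equation}
This is the claim, since $-\cL$ is similar to $\sL$.
\end{proof}

\subsection{The entropy of a fluctuation}
Fix $P$ and the corresponding $\omega$. Define
\[
\mathrm{Ent}(\psi):=\Tr(\psi^*\psi\ln\psi^*\psi)-\|\psi\|^2\ln\|\psi\|^2,\qquad F(\psi):=\mathrm{Ent}(\psi)-\Tr(\psi^*\psi\ln\omega).
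\]
Both are homogeneous of degree two. If $\psi=\psi P$ is a unit vector, then $F(\psi)=D(\psi^*\psi\|\omega_P)$. The function $F$ is $C^1$ away from $0$, because $x^2\ln x^2$ is $C^1$ on $\RR$. At a unit vector its differential is
\[
dF(\psi)[\eta]=2\re\langle\eta,\Xi(\psi)\rangle,\qquad\Xi(\psi):=\psi\ln(\psi^*\psi)-\psi\ln\omega .
\]

\begin{lemma}\label{lem:tri}
Let $\rho,\rho'$ be faithful states. Denote by $\mathrm l_\rho$ left multiplication by $\rho$ and by $\mathrm r_{\rho'}$ right multiplication by $\rho'$. Then, with a universal constant $C$,
\[
\langle\varphi,\ln(\mathrm l_\rho+\mathrm r_{\rho'})\varphi\rangle\le\mathrm{Ent}(\varphi)+C\|\varphi\|^2 .
\]
\end{lemma}
\begin{proof}
Take $\|\varphi\|=1$. Index the rows of $\varphi$ by an eigenbasis of $\rho$ and the columns by an eigenbasis of $\rho'$, with decreasing eigenvalues $\rho_i$ and $\rho'_j$. Let $\varphi_1$ keep the entries with $\rho_i\ge\rho'_j$, and put $\varphi_2=\varphi-\varphi_1$. By positivity of the relative entropy, the left side is at most
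\[
\ln2+\Tr(\varphi_1\varphi_1^*\ln\rho)+\Tr(\varphi_2^*\varphi_2\ln\rho')\le\ln2+\mathrm{Ent}(\varphi_1)+\mathrm{Ent}(\varphi_2)\le2\ln2+\mathrm{Ent}(\varphi_1\oplus\varphi_2).
\]
After inserting zero rows and columns, $\varphi\mapsto\varphi_1$ is a triangular truncation. By Matsaev's theorem \cite{GK}, triangular truncation is bounded in the Schatten $4$-norm, uniformly in the dimension. So the map $\varphi\mapsto\varphi_1\oplus\varphi_2$ is an isometry for the Schatten $2$-norm and has norm at most a universal $C_4$ for the $4$-norm. By interpolation,
\[
\|\varphi_1\oplus\varphi_2\|_p\le C_4^{2-4/p}\|\varphi\|_p\qquad(2\le p\le4),
\]
with equality at $p=2$. Differentiating there gives $\mathrm{Ent}(\varphi_1\oplus\varphi_2)\le\mathrm{Ent}(\varphi)+4\ln C_4$.
\end{proof}

The next lemma is our infinitesimal Rothaus inequality. The coefficient of $F(\varphi)$ in it is exactly $1$, which is what allows it to be iterated.

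\begin{lemma}\label{lem:jump}
Let $\|\psi\|=1$, $U\in\Gamma_\Lambda$ and $\varphi=\delta_U\psi$. Then
\[
\re\langle\varphi,\delta_U\Xi(\psi)\rangle\le F(\varphi)+C\|\varphi\|^2+C\|\varphi\|\,R_U(\psi),
\]
where
\[
R_U(\psi):=\int_\RR\e^{-|t|}\Big(\|\delta_{U(t+i/2)}\psi\|+\|\delta_{U(t-i/2)}\psi\|+\|\delta_{U^*(t)}\psi\|+\|\delta_{U^*(t-i)}\psi\|\Big)dt .
\]
\end{lemma}
\begin{proof}
Both sides are continuous in $\psi$, so we may assume that $\psi$ is invertible. Let
\[
\hat\psi=\begin{pmatrix}0&\psi\\\psi^*&0\end{pmatrix},
\]
with real non-zero eigenvalues $\lambda_i$. The operators $U$, $\sigma$ and $\delta_U$ act on such matrices block by block. For $f(x)=x\ln x^2$, the upper right block of $f(\hat\psi)$ is $\psi\ln\psi^*\psi$. Since $\tilde U$ commutes with $\cN$,
\[
\delta_U(\psi\ln\omega)=\varphi\ln\omega+\psi[\tilde U,\ln\sigma].
\]
Hence $\delta_U\Xi(\psi)+\varphi\ln\omega$ is the upper right block of
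\[
\Theta:=\delta_Uf(\hat\psi)-\hat\psi\,[\tilde U,\ln\sigma].
\]

Write $U=\sum_\nu U_\nu$ with $[\ln\sigma,U_\nu]=\nu U_\nu$, so that $\tilde U_\nu=\e^{-\nu/2}U_\nu$. In an eigenbasis of $\hat\psi$,
\[
(\delta_{U_\nu}\hat\psi)_{ij}=(U_\nu)_{ij}\big(\lambda_j-\e^{-\nu/2}\lambda_i\big),\qquad
\Theta_{ij}=\sum_\nu(U_\nu)_{ij}\big(f(\lambda_j)-f(\e^{-\nu/2}\lambda_i)\big).
\]
Put $u_{ij}=\ln(\lambda_i^2/\lambda_j^2)$ and $k_\pm(u)=u/(1\mp\e^{-u/2})$. The divided difference of $f$ at $\lambda_j$ and $\e^{-\nu/2}\lambda_i$ equals $\ln\lambda_j^2+k_\pm(u_{ij}-\nu)$, where $\pm$ is the sign of $\lambda_i\lambda_j$. The functions $k_\pm$ are analytic near the strip $|\im u|\le1$, and on that strip $|k_\pm(u)-\max(\re u,0)|\le C$. Also $|\ln(\lambda_i^2+\lambda_j^2)-\ln\lambda_j^2-\max(u_{ij},0)|\le\ln2$. Therefore
\begin{equation}\label{theta}
\Theta_{ij}=\ln(\lambda_i^2+\lambda_j^2)\,(\delta_U\hat\psi)_{ij}+\sum_\nu M_{ij}(\nu)\,(\delta_{U_\nu}\hat\psi)_{ij},
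\end{equation}
where $M_{ij}$ is analytic near the strip and $|M_{ij}(\nu)|\le C+|\nu|$ on it, uniformly in $i,j$.

Shifting the contour in the Fourier transform gives
\[
\frac{M_{ij}(\nu)}{\cosh(\nu/2)}=\int w_{ij}(t)\,\e^{i\nu t}dt,\qquad|w_{ij}(t)|\le C\e^{-|t|}.
\]
The last sum in \eqref{theta} then equals
\[
\frac12\int w_{ij}(t)\,\big(\delta_{U(t+i/2)}\hat\psi+\delta_{U(t-i/2)}\hat\psi\big)_{ij}\,dt .
\]
We have $\delta_{U(z)}\psi^*=-(\delta_{U^*(\bar z-i/2)}\psi)^*$. By Minkowski's inequality, the matrix with these entries has Hilbert--Schmidt norm at most $CR_U(\psi)$.

Since $\hat\psi^2=\psi\psi^*\oplus\psi^*\psi$, the upper right block of the first term in \eqref{theta} is $\ln(\mathrm l_{\psi\psi^*}+\mathrm r_{\psi^*\psi})\varphi$. Pair with $\varphi$ and apply Lemma \ref{lem:tri}.
\end{proof}

\subsection{Entropy on the kernels}

\begin{lemma}\label{lem:end}
We have $\kappa(P)\le n|\cU|$. For every $S$ and every unit vector $\psi=\psi P\in\ker\sM_S$,
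\[
F(\psi)\le C|S|\ln\kappa(P)+\ln\Delta(P).
\]
\end{lemma}
\begin{proof}
Let $x\in Z$. A uniform element of $\Gamma_Z$ is distributed as $S_{\{x,y\}}u_xg$, where $y\in Z$, $u\in\cU$ and $g\in\Gamma_{Z\setminus\{x\}}$ are independent and uniform, and $S_{\{x,x\}}:=\II$. Apply this successively to the sites of $S$. If $Y\ge0$ commutes with $\Gamma_{\Lambda\setminus S}$, then $\bar Y$ is a uniform average of at most $(n|\cU|)^{|S|}$ terms $gYg^*$. One of them has $g=\II$, and each $g$ is a product of $|S|$ elements of groups $\Gamma_e$. This proves the first claim.

If $|S|>n/2$, then $F(\psi)\le\ln\|\omega^{-1}\|\le Cn+\ln\Delta(P)$, which suffices. Otherwise $\psi=X\sqrt\sigma$, where $X=XP$ commutes with $\Gamma_{\Lambda\setminus S}$. Put $Y=X^*X$. For $g$ as above, Lemma \ref{lem:loc}(i) gives
\[
\Tr(\sigma gYg^*)=\|\psi\,\sigma^{-1/2}g^*\sigma^{1/2}\|^2\le4^{|S|}.
\]
Since $\bar Y\in\cN$, the operator $\sigma\bar Y$ is thus at most $4^{|S|}$ times an $E_*$-invariant state supported in $P$. By \eqref{index},
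\[
\psi^*\psi=\sqrt\sigma\,Y\sqrt\sigma\le\kappa(P)^{|S|}\,\sigma\bar Y\le(4\kappa(P))^{|S|}\Delta(P)\,\omega_P .
\]
Operator monotonicity of the logarithm concludes the proof.
\end{proof}

\subsection{Proof of the weak logarithmic Sobolev inequality}
Theorem \ref{thm:lsi} follows from \eqref{chain} and the next proposition, applied to $\psi=\sqrt\rho$.

\begin{proposition}\label{prop:mf}
Every unit vector $\psi=\psi P$ satisfies
\[
F(\psi)\le C\ln\kappa(P)\,\langle\psi,\sM_\emptyset\psi\rangle+\ln\Delta(P).
\]
\end{proposition}
\begin{proof}
Define a piecewise deterministic Markov process $(S_t,\psi_t)$, started at $(\emptyset,\psi)$, as follows. Between jumps, $S$ is constant and $\psi$ follows the normalised flow of $\e^{-t\sM_S/2}$. At rate $\|T_j\psi\|^2$ the process jumps to $(S\cup e_j,\,T_j\psi/\|T_j\psi\|)$. There are at most $n$ jumps, and the relation $\psi_t=\psi_tP$ is preserved.

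Let $\Psi(S,\psi)$ be $C^1$ on unit vectors and homogeneous of degree two in $\psi$. The normalisation term of the flow cancels the total jump rate, so the generator acts at unit vectors by
\[
\cG\Psi(S,\psi)=-\tfrac12\,d\Psi(S,\psi)[\sM_S\psi]+\sum_j\Psi(S\cup e_j,T_j\psi).
\]
We apply Dynkin's formula to three such functions. Write $\mu=\langle\psi,\sM_S\psi\rangle$, and $\mu_t$ for its value at time $t$.

\emph{Energy.} Proposition \ref{prop:boch} says that $\cG\mu\le-\mu/8$. Hence
\begin{equation}\label{en}
\EE\mu_t\le\e^{-t/8}\mu_0 .
\end{equation}

\emph{Removed sites.} Each jump adds two sites, so $\cG(|S|\,\|\psi\|^2)=2\mu$. By \eqref{en},
\begin{equation}\label{size}
\EE|S_t|\le16\mu_0 .
\end{equation}

\emph{Entropy.} We have
\[
\cG F=\sum_j\big(F(T_j\psi)-\re\langle T_j\psi,T_j\Xi(\psi)\rangle\big).
\]
The family $(U_j)$ is closed under adjoints. By Lemma \ref{lem:flow} for $\cQ_S$ and Minkowski's inequality, $\sum_jm_jR_{U_j}(\psi)^2\le C(\mu+|S|)$. Lemma \ref{lem:jump} and the Cauchy--Schwarz inequality then give
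\[
\cG F\ge-C\mu^{1/2}(\mu+|S|)^{1/2}.
\]
Using \eqref{en}, \eqref{size} and Cauchy--Schwarz once more,
\[
F(\psi)\le\EE F(\psi_t)+C\int_0^t(\EE\mu_s)^{1/2}\big(\EE\mu_s+\EE|S_s|\big)^{1/2}ds\le\EE F(\psi_t)+C\mu_0 .
\]

It remains to let $t\to\infty$. By Proposition \ref{prop:boch}, the squared distance from $\psi_t$ to $\ker\sM_{S_t}$ is at most $8\mu_t$, which tends to $0$ in mean. The projection onto this kernel commutes with right multiplication by $P$. The function $F$ is bounded and uniformly continuous on the unit sphere. So Lemma \ref{lem:end} and \eqref{size} give
\[
\limsup_{t\to\infty}\EE F(\psi_t)\le C\mu_0\ln\kappa(P)+\ln\Delta(P).
\]
Since $\kappa(P)\ge2$, the proposition follows.
\end{proof}

\section{Optimality of the diffusive scale}\label{s5}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:gap}]
Choose a traceless self-adjoint $v\in\fb$ with $\Tr v^2=q$. Put $\phi(x)=x_1/L$ and $X=\sum_x\phi(x)v_x$, where $v_x$ is $v$ acting at the site $x$. This observable commutes with the on-site couplings, and $\|[S_b,X]\|\le C/L$. By Proposition \ref{prop:bare}, $\cE(X\sqrt\sigma)\le CnL^{-2}$. It therefore suffices to show that $|X-Y|_\sigma^2\ge cn$ for all $Y\in\cN$.

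By Lemma \ref{lem:sep}, $\sigma$ is a mixture of states $\sigma_A$ that are maximally mixed on a random set $A$ and uncorrelated between $A$ and its complement. The set $A$ contains each site independently with probability $4/5$. Averaging over the permutations of $A$ is an orthogonal projection for $|\cdot|_{\sigma_A}$, and it fixes $Y$. With $\bar\phi_A$ the mean of $\phi$ on $A$, we get
\[
|X-Y|_{\sigma_A}^2\ge\sum_{x\in A}(\phi(x)-\bar\phi_A)^2\ge\frac1n\sum_{\{x,y\}\subset A}(\phi(x)-\phi(y))^2 .
\]
The expectation of the right side is at least $cn$.
\end{proof}

\section{Application to decoherence times}\label{s6}

As in \cite[Section 6]{BR}, we use the weak inequality at short times and the gap at long times. For the first stage we use Nash's argument \cite{DSC}, which needs no $\mathbb L_p$-regularity of the generator.

\begin{proof}[Proof of Theorem \ref{thm:deco}]
Let $\rho=P\rho P$ and put $\psi_t:=\omega^{-1/4}\cP_{*t}(\rho)\,\omega^{-1/4}$. Since $\sL$ commutes with multiplication by $\cN$, \eqref{gen} gives $\psi_t=\e^{-t\sL}\psi_0$. Moreover $\psi_t=P\psi_tP\ge0$ and $\Tr(\sqrt{\omega_P}\,\psi_t)=1$.

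Put $u(t)=\ln\|\psi_t\|^2$ and $\xi_t=\psi_t^2/\|\psi_t\|^2$. The relative entropy dominates the Petz--R\'enyi divergence of order $1/2$, so
\[
D(\xi_t\|\omega_P)\ge-2\ln\Tr(\sqrt{\xi_t}\sqrt{\omega_P})=u(t).
\]
With $c_1=CL^2\ln\kappa(P)$, Theorem \ref{thm:lsi} yields
\[
u'(t)=-2\,\cE(\sqrt{\xi_t})\le-\frac2{c_1}\big(u(t)-\ln\Delta(P)\big).
\]
Initially $u(0)\le\ln\|\omega^{-1}\|\le Cn+\ln\Delta(P)$. Hence $u(s)\le1+\ln\Delta(P)$ at the time $s=\frac{c_1}2\ln(Cn)$.

The conditional expectation $E$ is the orthogonal projection onto $\cN$ for the KMS inner product, so $E_*(\rho)=\omega^{1/4}(\Pi\psi_0)\,\omega^{1/4}$. For $t\ge s$, H\"older's inequality and $\Tr\omega_P=1$ give
\[
\|\cP_{*t}(\rho)-E_*(\rho)\|_1\le\|\psi_t-\Pi\psi_t\|\le\e^{-\lambda(t-s)}\sqrt{\e\,\Delta(P)} .
\]
The upper bounds now follow from $\lambda\ge cL^{-2}$, $\ln\Delta(P)\le C\ln n$ and Lemma \ref{lem:end}.

For the lower bound, take $X=X^*$ with $\cL(X)=-\lambda X$ and $\|X\|=1$. Then $E(X)=0$. If $\rho$ is a state with $|\Tr(\rho X)|=1$, then
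\[
\|\cP_{*t}(\rho)-E_*(\rho)\|_1\ge|\Tr(\rho\,\cP_t(X))|=\e^{-\lambda t}.
\]
Hence $\tau_\II(\eps)\ge\lambda^{-1}\ln\eps^{-1}\ge cL^2\ln\eps^{-1}$.
\end{proof}

\section{Illustration on the canonical ensemble}\label{s7}

Let $q=2$ and let $\fa=\fb$ be diagonal. This covers the XXZ model in arbitrary bounded longitudinal fields, and hard-core bosons with any finite-range hopping and interaction. The bath dephases the occupation numbers and exchanges neighbouring sites. The algebra $\cN$ is spanned by the $P_N$, so $\Delta(P_N)=1$ and $\omega_{P_N}=\sigma_N$.

\begin{proof}[Proof of Corollary \ref{cor:u1}]
By Theorems \ref{thm:lsi} and \ref{thm:deco}, it suffices to show that $\kappa(P_N)\le2(\e/\alpha)^2$.

Let $Y$ be as in \eqref{index} and put $s=|S|$. The operator $Y$ is already diagonal outside $S$. By the pinching inequality on $S$, we have $Y\le2^sY_0$, where $Y_0$ is the diagonal part of $Y$. On $N$-particle configurations, $Y_0$ is a function $y(\zeta)\ge0$ of the configuration $\zeta$ in $S$ alone. Moreover
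\[
\bar Y=\sum_\zeta p(\zeta)\,y(\zeta)\,P_N,
\]
where $p$ is the law of $\zeta$ under the uniform measure on $N$-particle configurations.

Suppose $p(\zeta)>0$. If $s\le\alpha n/2$, revealing the sites of $S$ one at a time gives $p(\zeta)\ge(\alpha/2)^s$. Otherwise $p(\zeta)\ge\binom nN^{-1}\ge(\alpha/\e)^{\alpha n}\ge(\alpha/\e)^{2s}$. In both cases $Y\le2^s(\e/\alpha)^{2s}\,\bar Y$.
\end{proof}

For $\fb=M_2(\CC)$ the Hamiltonian may be any Heisenberg model with bounded finite-range couplings, of either sign, and the bath is coupled only to the swaps. Here $\cN$ is non-commutative. In each sector of total spin, the state of the spin multiplet is preserved exactly, while everything else thermalises in time $O(L^2\ln^2n)$.

\section{Conclusion and open questions}

At high temperature, symmetric Gibbs samplers of non-commuting lattice Hamiltonians have a spectral gap of exact order $L^{-2}$, and their decoherence time is $L^2$ up to logarithmic factors.

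Three questions remain. First, our LSI carries the factor $\ln\kappa(P)$. It is absent from the classical result of \cite{Yau}, and we have removed it only for hard-core particles at non-extreme densities. Second, we need a small $\beta$ throughout, whereas in one dimension the results should hold at every temperature. Third, we treat the groups $\mathrm U(\fb)$, for which swaps and on-site operators generate all invariant observables. Other on-site representations, such as higher spins of $\mathrm{SU}(2)$, require further couplings and a substitute for the three-site computation in Proposition \ref{prop:boch}.

\appendix
\section{Proof of Lemma \ref{lem:loc}}\label{app}

Let $A$ be supported on a pair or on a box with sides at most $r$. Then
\begin{equation}\label{series}
A(z)=\sum_{m\ge0}\frac{(-i\beta z)^m}{m!}\ad_H^m(A),\qquad
\ad_H^m(A)=\sum[\Phi_{Z_m},\dots[\Phi_{Z_1},A]\dots].
\end{equation}
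In the last sum each $Z_i$ meets the union of the support of $A$ and $Z_1,\dots,Z_{i-1}$. There are at most $Ci$ choices for $Z_i$, and hence at most $C^mm!$ terms. All the boxes in a term lie within distance $Cm$ of the support of $A$.

(i) For $|z|\le1$, the $m$-th term of the series has norm at most $(C\beta)^m\|A\|$. Sum over $m\ge1$.

(ii) Expand $\tilde U$ and $(\tilde U')^*$ by \eqref{series}. The terms of orders $m$ and $m'$ commute unless $m+m'\ge1$ and $C(m+m')\ge\dist(e,e')$. The remaining commutators have norm at most $2(C\beta)^{m+m'}$. For small $\beta_0$ their sum is at most $C\beta\,\e^{-\dist(e,e')}$.

(iii) The operator $A$ is a linear combination of elements of $\Gamma_Z$ with coefficients at most $C\|A\|$. Each such element is a product of boundedly many $U\in\Gamma_e$ with $e\in\mathcal F$. These satisfy $\|\tilde U\|\le2$ by (i), and $\|\delta_U\psi\|^2\le2|\Gamma_e|\langle\psi,h_e\psi\rangle$ by definition. The Leibniz rule in \eqref{rules} gives the claim.

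(iv) Expand $[H,B](iy)$ as in \eqref{series}. The operator $\ad_H^{m+1}(B)$ is a sum of at most $C^{m+1}(m+1)!$ signed products. Each has one factor $B$ and $m+1$ factors $\Phi_Z$, with $Z$ within distance $C(m+1)$ of $e$. By (i), every factor $A$ satisfies $\|A\|,\|\tilde A\|\le C$. Apply the Leibniz rule to each product, and then (iii) to each $\Phi_Z$, first adding a neighbouring site if $Z$ is a single site. This gives
\[
\|\delta_{[H,B](iy)}\psi\|\le C\sum_{m\ge0}(C\beta)^m(m+1)^2\Big(\|\delta_B\psi\|+\sum_{b:\ \dist(b,e)\le C(m+1)}\|h_b^{1/2}\psi\|\Big).
\]
For small $\beta_0$, summing over $m$ yields (iv). \qed

\end{document}
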